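# On Minimum Area Homotopies of Polygons in Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the computational complexity of Plateau's problem: given a closed polygon in $\mathbb R^d$, contract it to a point while sweeping as little area as possible. Polynomial-time algorithms are known in the plane. We give an efficient polynomial-time approximation scheme in every fixed dimension. For $n$ vertices with $B$-bit coordinates, it finds a spanning disk whose area is within a factor $1+\varepsilon$ of the global minimum, in time $2^{O(d\log^3(1/\varepsilon))}(nB)^{O(1)}$. The polygon may be knotted or self-intersecting. We also prove that the exact problem is NP-hard for simple polygons in $\mathbb R^3$, and that, under the Exponential Time Hypothesis, the quasi-polynomial dependence on $1/\varepsilon$ cannot be made polynomial.

## 1 Introduction

Plateau's problem asks for a disk of least area with a prescribed boundary curve. Douglas [10] and Radó [23] proved that such a disk exists. In computational topology, its area is called the minimum homotopy area, and Chambers and Wang [7] proposed it as a measure of similarity between curves. Fasy, Karakoç, and Wenk [13] showed that a normal plane curve has a minimum homotopy built from contractions of self-overlapping subcurves. Polynomial-time algorithms in the plane are due to Nie [19] and Chang et al. [8]; see also Ivanov [17]. These methods rely on the faces into which a curve cuts the plane.

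A curve in space has no faces, and it can bound many locally minimal disks. Numerical methods such as [12, 22] compute stationary surfaces, which need not be global minima. Global methods are known when the surface may have arbitrary genus [11, 21, 24], because the discretized problem in codimension one is then a linear program. However, the resulting surface need not be a disk, and so it need not describe a homotopy. The known hardness results concern other problems: Agol, Hass, and Thurston [1] make the ambient 3-manifold part of the input, and Barequet, Dickerson, and Eppstein [3] ask for an embedded disk without additional vertices. To our knowledge, neither an approximation scheme nor a hardness result was known for least-area disks in $\mathbb R^3$.

Here, we provide both. For every closed polygon in $\mathbb R^d$, we compute a triangulated disk whose area is at most $1+\varepsilon$ times the minimum, in deterministic time $2^{O(d\log^3(1/\varepsilon))}(nB)^{O(1)}$ (Theorem 12). For simple polygons in $\mathbb R^3$, we show that the exact problem is NP-hard, and that time $2^{o(\log^{10/9}(1/\varepsilon))}(nB)^{O(1)}$ would contradict the Exponential Time Hypothesis (Theorem 15).

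The algorithm rests on a structural theorem. In its conformal parametrization, a least-area disk splits into a tree of pieces whose squared sizes sum to a constant times its area. Each piece can be replaced by a tile from a short list, and dynamic programming finds the best tree of tiles. This plan follows Arora's approximation schemes [2], except that we dissect the parameter domain of the unknown disk. We also use the classical length–area method, and truncated harmonic expansions as in the fast multipole method [14].

The hardness proof starts from a phenomenon visible in Figure 3(b) of [13]: a plane curve can force a homotopy to choose which face to sweep twice. We build such choices from commutators, as in picture-hanging puzzles [9]. After the curve is lifted slightly out of the plane, the choices interact through the Dirichlet energy of the height function. A calibration argument [15] gives the matching lower bound on the area.

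## 2 Preliminaries

In this section, we fix notation and recall the solution of Plateau's problem. All constants hidden by $O(\cdot)$ are absolute.

### 2.1 Polygons and Homotopy Area

A *closed polygon* $P$ in $\mathbb R^d$, where $d\ge3$, has vertices $p_0,\dots,p_n=p_0$ and edges $e_i=p_{i-1}p_i$. It is *simple* if it does not intersect itself. An input polygon has integer coordinates of absolute value at most $2^B$. We write $|\alpha|$ for the length of a path $\alpha$ and $\bar\alpha$ for its reverse.

A *filling* of a closed rectifiable curve $C$ is a Lipschitz map $F$ of the closed disk whose boundary traces $C$. Equivalently, it is a Lipschitz homotopy from $C$ to a point. It need not be injective. We set
$$\operatorname{Area}(F)=\int|F_x\wedge F_y|,\qquad \sigma(C)=\inf_F\operatorname{Area}(F).$$
By the area formula, $\operatorname{Area}(F)$ is the swept area counted with multiplicity, as in [13]. We use the following standard facts.

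**Observation 1.**

(a) The value $\sigma(C)$ does not change if we reparametrize $C$, delete a subpath $\alpha\bar\alpha$, or replace a subpath contained in a line by the segment with the same endpoints.

(b) For paths with common endpoints, $\sigma(\alpha\bar\gamma)\le\sigma(\alpha\bar\beta)+\sigma(\beta\bar\gamma)$.

(c) The cone over $C$ from one of its points has area at most $|C|^2$. If $\alpha$ and $\beta$ are pointwise within distance $\delta$, then the straight-line homotopy between them has area at most $\delta(|\alpha|+|\beta|)$.

(d) If $F$ takes values in the plane, then almost every point has finitely many preimages. Their number is at least the absolute value of the winding number of $C$ about the point, and has the same parity.

### 2.2 Least-Area Disks

Let $\mathbb H$ be the open upper half-plane, and let $L_i$ be the line through $e_i$. We quote the theorem of Douglas and Radó together with the Schwarz reflection principle; see [18, Chapter II] and [20, §7].

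**Theorem 2 (Least-Area Disk).** *For every simple closed polygon $P$, there is a continuous map $f:\overline{\mathbb H}\cup\{\infty\}\to\mathbb R^d$ with the following properties.*

1. *It maps $\mathbb R\cup\{\infty\}$ homeomorphically onto $P$, with $f(\infty)=p_0$ and $f(z_i)=p_i$ for some $z_1<\dots<z_{n-1}$.*
2. *It is harmonic in $\mathbb H$ and conformal, meaning that $f_x\perp f_y$ and $|f_x|=|f_y|$.*
3. *It satisfies $\operatorname{Area}(f)=\frac12\int_{\mathbb H}|\nabla f|^2=\sigma(P)$.*
4. *It extends harmonically across the open interval mapped into $e_i$, where $f(\bar z)$ is the reflection of $f(z)$ in $L_i$.*

We write $A=\sigma(P)$, $Z=\{z_1,\dots,z_{n-1}\}$, and $\rho(z)=\operatorname{dist}(z,Z)$. The open disk with center $z$ and radius $s$ is $D(z,s)$.

**Lemma 3 (Gradient Bound).** *We have $\rho|\nabla f|\le2\sqrt A$ on $\overline{\mathbb H}\setminus Z$. Moreover, the image of $f$ lies within distance $5n\sqrt A$ of $P$.*

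*Proof.* By reflection, $f$ is harmonic on $D(z,\rho(z))$, and the integral of $|\nabla f|^2$ over this disk is at most $4A$. Since $|\nabla f|^2$ is subharmonic, the first claim follows.

Given $x+iy\in\mathbb H$, choose $x'\in[x,x+y]$ with $\rho(x')\ge y/(2n)$. Move horizontally to $x'+iy$ and then down to $x'$. The image of this path has length at most $2\sqrt A(1+2n)$. ∎

### 2.3 Self-Intersecting Polygons

To apply Theorem 2 to an arbitrary polygon, we first remove its self-intersections. A similar step is used in [6].

**Lemma 4 (Perturbation).** *Let $n\ge4$, and let $P_\delta$ have vertices $p_i+\delta(i,i^2,i^3,0,\dots,0)$ for $0\le i<n$. There is a constant $c$ such that $P_\delta$ is simple whenever $0<\delta\le(n2^B)^{-c}$. An annulus of $2n$ triangles, of area at most $\delta\sqrt d\,(n2^B)^{O(1)}$, joins $P$ to $P_\delta$.*

*Proof.* Consider the orientation determinant of four vertices in the first three coordinates. It is a cubic polynomial in $\delta$ with integer coefficients of size $(n2^B)^{O(1)}$, and its leading coefficient is a nonzero Vandermonde determinant. Hence it has no root in the stated range. So no four vertices are coplanar, and $P_\delta$ is simple. For the annulus, join corresponding edges by two triangles. ∎

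**Lemma 5 (Area Lower Bound).** *If $n\ge4$ and no three consecutive vertices of $P$ are collinear, then $\sigma(P)\ge2^{-(ndB)^{O(1)}}$.*

*Proof.* The polygon is a locally injective closed path in its image $X$, which is a graph. Hence it is not contractible in $X$.

For any set of edges, consider the least $\mu$ for which their closed $\ell_\infty$-neighborhoods of radius $\mu$ have a common point. This is the value of a linear program of polynomial size. Thus, for some $\mu\ge2^{-(ndB)^{O(1)}}$, a set of neighborhoods intersects only if the corresponding edges do. All these sets are convex polytopes. By the nerve theorem, the inclusion of $X$ into its $\mu$-neighborhood is a homotopy equivalence.

For small $\delta$, the least-area disk of $P_\delta$ must therefore leave this neighborhood. Lemma 3 gives $5n\sqrt{\sigma(P_\delta)}\ge\mu/2$. Now let $\delta\to0$. ∎

## 3 Structure of a Least-Area Disk

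In this section, $P$ is simple and $f$ is the map of Theorem 2. We show that the disk is thin away from the vertices of $P$, and then we cut it into a tree of pieces.

### 3.1 Thin Parts

For $q\in\mathbb R^d$, let $r(q)$ be the distance from $q$ to the nearest vertex of $P$. The next lemma is what keeps the running time polynomial in $B$.

**Lemma 6 (Thinness Away from the Vertices).** *Let $z\in\overline{\mathbb H}\setminus Z$, $q=f(z)$, and $r=r(q)$.*

(a) *We have $\rho(z)\,|\nabla f(z)|\,r=O(n^4A)$.*

(b) *Suppose that $r\ge12n\sqrt A$. Let $Y\subset\overline{\mathbb H}$ be a connected set containing $z$ whose image lies within distance $r/2$ of $q$. If $e_i$ and $e_j$ meet $f(Y\cap\mathbb R)$, then the angle between $L_i$ and $L_j$ is $O(n^3A/r^2)$.*

*Proof.* If $r<12n\sqrt A$, then (a) follows from Lemma 3. So assume $r\ge12n\sqrt A$. Put $g=|f-q|$ and $s=8A/r$, and define $\theta\in(0,\pi/2)$ by $\sin\theta=128n^2A/r^2$.

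We choose a radius $t\in(r/2,r)$ by excluding three sets.

- We exclude $t$ if the image of the level set $\{g=t\}$ has length greater than $s$, counted with multiplicity. By the coarea formula, these radii have measure at most $r/8$.
- Suppose that $L_i$ and $L_j$ make an angle greater than $\theta$. The points of $L_i$ within distance $s$ of $L_j$ lie in a segment of length $2s/\sin\theta=r/(8n^2)$. We exclude their distances from $q$. Over all ordered pairs, this has measure at most $r/8$.
- We exclude the critical values of $g$ and of $g|_{\mathbb R}$, which have measure zero.

Some $t$ remains. Let $U$ be the component of $\{g\le t\}$ containing $z$. It is a compact surface with corners that avoids $Z$, and it has no holes by the maximum principle. Its boundary consists of arcs of $\{g=t\}$ and intervals of $\mathbb R$. Each interval maps onto a chord of the ball of radius $t$ about $q$, and each edge supplies at most one chord.

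Consecutive chords have endpoints on the sphere within distance $s$ of each other. By the choice of $t$, their lines make an angle of at most $\theta$. Hence the lines of any two chords make an angle of at most $n\theta$. Since $Y\subset U$, this proves (b).

Let $D=D(z,\rho(z)/2)$. By Lemma 3, $g\le2\sqrt A$ on $D\cap\overline{\mathbb H}$, so this set lies in $U$. Let $\Pi$ be the orthogonal projection along one of the chords. If $D$ meets $\mathbb R$, we take the chord containing $f(D\cap\mathbb R)$. If there are no chords, any direction will do. The curve $\Pi f(\partial U)$ has length at most
$$s+n\cdot2r\cdot n\theta=O(n^4A/r).$$
By the maximum principle, the same bound holds for the diameter of $\Pi f(U)$. By reflection, $\Pi f(D)$ has at most twice this diameter. The gradient estimate for harmonic functions now gives $\rho(z)|\nabla\Pi f(z)|=O(n^4A/r)$. Finally, conformality implies $|\nabla\Pi f|^2\ge\frac12|\nabla f|^2$, which proves (a). ∎

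### 3.2 Box Decompositions

We build an infinite binary tree of intervals. Its root is $I_0=[-T,T]$, where $T>2\max|z_i|$. Each node $I=[a,b]$ is split into children $I'$ and $I''$ at a point $m_I$ of its middle third, subject to
$$\rho(m_I)\ge|I|/(12n).\tag{1}$$
The admissible points have measure at least $|I|/6$.

Let $h_I$ be the length of the parent of $I$, and put $h_{I_0}=2|I_0|$. Thus $\frac32|I|\le h_I\le3|I|$. We define
$$Q_I=I\times[0,h_I],\qquad W_I=I\times[|I|,h_I],$$
so that $Q_I=W_I\cup Q_{I'}\cup Q_{I''}$. The *frame* of $I$ consists of $W_I$ and three vertical *legs*, which join $W_I$ to $a$, $m_I$, and $b$. Let $\alpha_I$ be the restriction of $f$ to the left, top, and right sides of $Q_I$. The paths $\alpha_I$, $\alpha_{I'}$, and $\alpha_{I''}$ are all defined on the frame of $I$.

For $z=x+iy\in\mathbb H$, put $D_z=D(z,y/4)$ and $G(z)=\sup_{D_z}|\nabla f|$. The *size* of $I$ is
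$$\ell_I=\sup\ |I|^{1/4}y^{3/4}G(x+iy),$$
where the supremum is over the points of the frame with $y>0$. We also write $r_I=r(f(m_I))$.

**Lemma 7 (Square-Summable Decomposition).** *The points $m_I$ can be chosen so that the following hold.*

(a) *$\sum_I\ell_I^2=O(A)$, where the sum is over the whole tree.*

(b) *The paths $\alpha_I,\alpha_{I'},\alpha_{I''}$ have length $O(\ell_I)$. For $z\in\mathbb H$ in the frame of $I$, the set $f(D_z)$ lies within $O(\ell_I)$ of $f(m_I)$.*

(c) *$\ell_Ir_I=O(n^5A)$.*

(d) *If $I\cap Z=\emptyset$ and $J\subseteq I$ is a node, then $\ell_J=O(n\sqrt A\,|J|/|I|)$.*

(e) *$|\alpha_{I_0}|\to0$ as $T\to\infty$.*

*Proof.* Subharmonicity gives
$$y^2G(z)^2=O\Big(\int_{D(z,y/2)}|\nabla f|^2\Big).\tag{2}$$
Define $\lambda_I(x)=\sup_{0<y\le|I|}|I|^{1/4}y^{3/4}G(x+iy)$. By (2),
$$\lambda_I(x)^2=O\Big(\iint_{|u-x|\le v\le2|I|}|\nabla f(u+iv)|^2\,(|I|/v)^{1/2}\,du\,dv\Big).$$
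We average over the admissible $x$. A fixed point $u+iv$ contributes for a set of $x$ of measure at most $2v$. Hence we can choose $m_I$ with $\lambda_I(m_I)^2=O(E_I)$, where
$$E_I=\iint_{\operatorname{dist}(u,I)\le v\le5|I|}|\nabla f(u+iv)|^2\,(v/|I|)^{1/2}\,du\,dv.$$

Lengths shrink by a factor of at least $3/2$ in each generation. So, for fixed $u+iv$ and $k\ge0$, only $O(1)$ nodes satisfy both $2^kv\le5|I|<2^{k+1}v$ and $\operatorname{dist}(u,I)\le v$. Summing the weights over $k$ gives $\sum_IE_I=O(A)$.

By (2), the rectangle $W_I$ contributes $O(E_I)$ to $\ell_I^2$, as does the middle leg. If $m_I$ is an endpoint of a descendant $J$, then
$$\lambda_J(m_I)^2\le(|J|/|I|)^{1/2}\lambda_I(m_I)^2.$$
There are two such descendants in each generation, so these terms sum to $O(E_I)$. The legs at $\pm T$ are summed in the same way, since $\lambda_{I_0}(\pm T)^2=O(A)$ by Lemma 3. This proves (a).

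Part (b) follows by integrating $G\le\ell_I|I|^{-1/4}y^{-3/4}$ along the frame, and then along a radius of $D_z$.

By (1), applied to $I$ and its ancestors, $\rho\ge|I|/(12n)$ on the frame of $I$. Since $\rho(z)\ge y$, we have $\rho\ge|I|/(16n)$ on the corresponding disks $D_z$. Thus $\ell_I$ is at most $O(n)$ times the supremum of $\rho|\nabla f|$ on these disks. Their images lie within $O(\sqrt A)$ of $f(m_I)$. If $r_I$ exceeds a large constant times $\sqrt A$, then (c) follows from Lemma 6(a). Otherwise it follows from $\ell_I=O(\sqrt A)$.

If $I\cap Z=\emptyset$, then $\rho\ge|I|/(16n)$ on $D_z$ for every $z\in Q_I\cap\mathbb H$. Lemma 3 then gives (d).

For (e), apply subharmonicity to disks of radius $T/2$ centered on the three sides of $Q_{I_0}$. This bounds $|\alpha_{I_0}|^2$ by a constant times the integral of $|\nabla f|^2$ over $\mathbb H\setminus D(0,T/2)$, which tends to zero. ∎

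## 4 Construction of a Near-Minimum Homotopy

In this section, we replace the pieces of the decomposition by tiles that can be listed without knowing $f$. Until Section 4.4, the polygon $P$ is simple and scaled so that $1\le A\le4$. We fix $\eta>0$ below a sufficiently small absolute constant, with $1/\eta$ an integer, and put
$$M=\eta^{-4},\qquad K=n/\eta.$$

### 4.1 Arches and Seams

An *arch* with *labels* $(i,j)$, where $i\le j$, is a rectifiable path from a point of $L_i$ to a point of $L_j$. It may be constant. Each $\alpha_I$ is an arch, labeled by the edges that contain its endpoints.

Two arches $\alpha,\beta$ with the same labels form a closed curve together with one segment in $L_i$ and one in $L_j$. We call this curve their *seam*, and denote its minimum homotopy area by $\Delta(\alpha,\beta)$. By Observation 1, $\Delta$ satisfies the triangle inequality.

For polygonal arches, divide each of the two segments into $M$ equal parts. Let $\tau(\alpha,\beta)$ be the least area of a triangulation of the resulting polygon without further vertices, where triangles may intersect or be degenerate. The usual cubic dynamic program computes $\tau$; see [4].

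**Lemma 8 (Triangulating a Seam).** *Let $\alpha,\beta$ be polygonal arches with the same labels, and put $v=|\alpha|+|\beta|$.*

(a) *We have $\tau(\alpha,\beta)\le(1+O(1/M))\,\Delta(\alpha,\beta)+O(v^2)$.*

(b) *If the arches are pointwise within distance $\delta$ and their edges have length at most $\delta$, then $\tau(\alpha,\beta)=O(\delta v)$.*

*Proof.* For (a), cut off each arch along its chord by a fan of triangles. This costs $O(v^2)$ and changes $\Delta$ by $O(v^2)$. A quadrilateral $abb'a'$ remains, with $ab\subset L_i$ and $|a-a'|,|b-b'|\le v$. Put $L=|b-a|$. For $t\in[0,1]$, let $h(t)\le v$ be the distance from $(1-t)a'+tb'$ to $L_i$.

Join corresponding subdivision points of $ab$ and $a'b'$, and add a diagonal in each cell. The joining segments have length at most $v$, and $|(b'-a')-(b-a)|\le2v$. So cell $k$ has area at most
$$\frac{L}{2M}\Big(h\big(\tfrac kM\big)+h\big(\tfrac{k+1}M\big)\Big)+\frac{v^2}M.$$
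The function $h$ is the norm of an affine function, so its Lipschitz constant is $O(\int_0^1h)$. The total area is therefore at most $(1+O(1/M))L\int_0^1h+v^2$.

It remains to show that every filling of the quadrilateral has area at least $L\int_0^1h-O(v^2)$. This is trivial if $L\le4v$. Otherwise, let $x$ be the coordinate along $L_i$ with $x(a)=0$ and $x(b)=L$, and apply the 1-Lipschitz map $p\mapsto(x(p),\operatorname{dist}(p,L_i))$. Over $v<x<L-v$, the image curve winds once around the points between the axis and the image of $a'b'$. Along $a'b'$, we have $dx/dt\ge L-2v$. Observation 1(d) gives the bound.

For (b), cut off the two subdivided segments by degenerate triangles. Then advance along both arches, adding a triangle whenever a vertex of either is passed. Each triangle has an edge of an arch as its base and has height at most $3\delta$. ∎

### 4.2 Tiles

The *template* consists of two triangulated $M\times M$ grids placed side by side, together with three paths of $M$ edges. The paths hang from the left, middle, and right vertices of the bottom row. Their free ends are the *feet*. We identify the template with the frame of a node $I$ by dividing $W_I$ vertically above $m_I$, and spacing the vertices uniformly in each rectangle and each leg.

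A *shape* assigns a point of $\mathbb Q^d$ to every template vertex other than the feet.

**Lemma 9 (Few Shapes Suffice).** *In time $2^{O(d\log^3M)}$, one can list a set $\mathcal S$ of shapes, depending only on $d$ and $M$, with the following property. For every node $I$, every $s>\ell_I$, and every point $o$ with $|o-f(m_I)|\le s$, some $S\in\mathcal S$ satisfies*
$$|o+sS(v)-f(v)|\le s/M^2$$
*at all template vertices $v$ other than the feet.*

*Proof.* Divide each rectangle into $16\times16$ congruent blocks. Cut each leg at the heights $(8/9)^k|I|$, stopping below height $|I|/M$. This gives $O(\log M)$ blocks per leg. A block with center $z=x+iy$ has the form
$$\{\,z+\tfrac y4(a\xi+ib\zeta):\ \xi,\zeta\in[-1,1]\,\},\qquad 0\le a,b\le\tfrac14,$$
with $a=0$ on the legs. The block containing a template vertex, and the coordinates of that vertex in the block, do not depend on $I$.

By Lemma 7(b), the harmonic map $(f-o)/s$ has norm $O(1)$ on $D_z$. On the block it therefore equals
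$$\operatorname{Re}\sum_{k\ge0}c_k(a\xi+ib\zeta)^k,\qquad c_k\in\mathbb C^d,\quad|c_k|=O(1).$$
As a power series in $\xi$ and $\zeta$, its coefficients of degree $k$ have total norm $O(2^{-k})$. Truncate at degree $O(\log M)$, and round each coefficient to a rational cubical lattice whose cells have diameter $M^{-O(1)}$. The error is then at most $M^{-2}$.

Each rounded coefficient has $M^{O(d)}$ possible values. A rectangular block has $O(\log^2M)$ coefficients and a leg block has $O(\log M)$, so there are $O(\log^2M)$ in total. We obtain $\mathcal S$ by listing all choices and evaluating the polynomials at the template vertices. ∎

Next, we choose rational *anchors* on each edge $e_j$, so that every $q\in e_j$ has an anchor on $e_j$ within distance
$$K^{-10}\max(K^6,r(q)).\tag{3}$$
To do so, consider each vertex $p$ and each radius $R=K^6,2K^6,4K^6,\dots$, until $R$ exceeds the diameter of $P$. Cover the part of $e_j$ within distance $2R$ of $p$ by $O(K^{10})$ points at spacing at most $RK^{-10}$.

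A *tile* is specified by labels $i\le j\le k$, an anchor $o$ on $e_j$, a scale $s\in K^{-4}\mathbb Z\cap[0,K]$, and a shape $S\in\mathcal S$. It is the following piecewise linear map of the template. A vertex $v$ other than a foot goes to $o+sS(v)$. The three feet go to the orthogonal projections of their neighbors onto $L_i$, $L_j$, and $L_k$, respectively. Like a frame, a tile has an *outer*, a *left*, and a *right* arch. Their labels are $(i,k)$, $(i,j)$, and $(j,k)$.

We call a node $I$ *near* if $r_I\le K^6$, and *far* otherwise. Let $s_I$ be the least multiple of $K^{-4}$ that exceeds $\ell_I$.

**Lemma 10 (Replacing a Frame by a Tile).** *For each node $I$, there is a tile whose arches have the labels of $\alpha_I,\alpha_{I'},\alpha_{I''}$ and which has the following properties. Here $\alpha$ is any of these three arches, and $\hat\alpha$ is the corresponding arch of the tile.*

(a) *If $I$ is near, then the tile has area at most $\operatorname{Area}(f|_{W_I})+O(\eta s_I^2)$. The arch $\hat\alpha$ is pointwise within $O(\eta s_I)$ of $\alpha$, its edges have length $O(\eta s_I)$, and*
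$$|\hat\alpha|\le|\alpha|+O(\eta s_I),\qquad\Delta(\alpha,\hat\alpha)=O(\eta s_I^2).$$

(b) *If $I$ is far, then the tile has area zero, $|\hat\alpha|=O(1/K)$, and $\Delta(\alpha,\hat\alpha)=O(K^{-2})$.*

*Proof.* Take the labels $i,j,k$ from the frame, and let $o$ be an anchor for $f(m_I)$ as in (3).

Suppose that $I$ is near. Then $|o-f(m_I)|\le K^{-4}\le s_I\le K$. We use the scale $s_I$ and the shape given by Lemma 9.

First consider the piecewise linear interpolant of $f$ on the template. On $W_I$, the first and second derivatives of $f$ are $O(\ell_I/|I|)$ and $O(\ell_I/|I|^2)$, and the grid triangles have bounded aspect ratio. So interpolation changes the area by $O(\ell_I^2/M)$. It does not increase the length of any arch. The image under $f$ of each template edge has length $O(M^{-1/4}\ell_I)=O(\eta\ell_I)$.

Passing from the interpolant to the tile moves each vertex other than a foot by at most $s_I/M^2$. This changes the area by $O(s_I^2/M)$ and the arch lengths by $O(s_I/M)$. Each foot moves by $O(\eta s_I)$, because its original position lies on the line onto which we project. The bound on $\Delta$ follows from Observation 1(c). This proves (a).

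Suppose that $I$ is far. We use scale zero. Put $\delta=n^5/r_I\le1/K$ and $u=o-f(m_I)$. The vector $u$ is parallel to $L_j$, and $|u|\le r_IK^{-10}$. By Lemma 7(b) and (c), the arch $\alpha$ has length $O(\delta)$, and the image of the frame lies within $O(\delta)$ of $f(m_I)$. Lemma 6(b), applied to the frame, shows that $L_i,L_j,L_k$ make angles of at most $\theta=O(n^3/r_I^2)$. In particular, $\theta|u|=O(\delta)$.

Translate $\alpha$ by $u$, and join its endpoints back to their lines by perpendiculars. Call the resulting arch $\alpha^*$. The translation and two right triangles give
$$\Delta(\alpha,\alpha^*)\le|\alpha||u|+\theta|u|^2=O(\delta|u|)=O(K^{-5}).$$
The arch $\alpha^*$ has length $O(\delta)$ and lies within $O(\delta)$ of $o$. Hence both lines pass within $O(\delta)$ of $o$, and $|\hat\alpha|=O(\delta)$. The seam of $\alpha^*$ and $\hat\alpha$ has length $O(\delta)$, so $\Delta(\alpha^*,\hat\alpha)=O(K^{-2})$. This proves (b). ∎

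### 4.3 Main Theorem

An *assembly* is a finite rooted binary tree of tiles, joined by seams as follows.

- The outer arch of the root has labels $(1,n)$ and is joined to the constant arch $p_0$.
- Each left or right arch is either *capped* or joined to the outer arch of a child, which must have the same labels.
- An arch with labels $(i,i+1)$ may be capped by joining it to the constant arch $p_i$. An arch with labels $(i,i)$ may be capped by joining it to the constant arch at its own first point. No other arch may be capped.

The *cost* of an assembly is the total area of its tiles plus the sum of $\tau$ over its seams.

The tiles and triangulated seams form a disk whose area equals this cost. For $i=1,\dots,n$ in turn, its boundary runs from $p_{i-1}$ to $p_i$ inside $L_i$. After adding degenerate triangles, we obtain a filling of $P$.

**Theorem 11 (Main Theorem).** *Some assembly of at most $K^8$ tiles has cost at most $A+O(\eta)$.*

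*Proof.* Call an arch *short* if its length is at most $1/K$. By Lemma 7(e) and the continuity of $f$, we can choose $T$ so that $\alpha_{I_0}$ is short and $\Delta(p_0,\alpha_{I_0})\le K^{-2}$.

*Choosing the nodes.* A node is *marked* if it meets $Z$, and it is a *fork* if both children are marked. There are $n-2$ forks. Starting at the root or at a child of a fork, follow marked children until a fork is reached. This partitions the marked nodes into $2n-3$ *chains*. A chain either ends with a fork or is infinite and shrinks to some $z_i$. All arches $\alpha_I$ in one chain have the same labels.

Consider a chain $J_1\supset J_2\supset\cdots$ in which some $\alpha_{J_k}$ is short. Let $a$ and $b$ be the first and last such indices, and discard the nodes $J_k$ with $a\le k<b$. In an infinite chain, all sufficiently deep arches are short by Lemma 7(a) and (b). There we set $b=\infty$ and $Q_{J_b}=\emptyset$. We keep all marked nodes that are not discarded. In particular, we keep every fork.

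If a kept marked node $I$ is not a fork, then its frame carries an arch that is not short. Hence $\ell_I=\Omega(1/K)$. By Lemma 7(a) and (c), there are $O(K^2)$ such nodes, and each has $r_I=O(n^5K)$.

For the unmarked child $I^*$ of each such node, we also keep every node $J\subseteq I^*$ with $|J|\ge|I^*|/K^5$. There are $O(K^5)$ of these. The point $f(m_J)$ lies on the segment joining the endpoints of $\alpha_{I^*}$, so $r_J\le r_I+O(1)$.

We have kept $O(K^7)$ nodes, which is at most $K^8$, and Lemma 7(a) gives
$$\sum_{I\text{ kept}}s_I^2=O(1).\tag{4}$$
Since $\eta$ is small, every kept node other than a fork is near. By Lemma 7(b) and (c), all three arches of a far fork are short.

*Joining the tiles.* We replace each kept node by its tile from Lemma 10. There are three kinds of seams.

First, each chain with a short arch has a seam that bridges the indices $a$ to $b$, even if $a=b$. Its upper arch belongs to the tile of the parent of $J_a$, or is $p_0$ if $J_a$ is the root. Its lower arch belongs to the tile of $J_b$, or is $p_i$ if the chain is infinite. For finite $b$, the map $f$ is smooth between the two arches, so
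$$\Delta(\alpha_{J_a},\alpha_{J_b})\le\operatorname{Area}(f|_{Q_{J_a}\setminus Q_{J_b}}).$$
For an infinite chain, $\Delta(\alpha_{J_k},p_i)\to0$, so the same inequality holds with $p_i$ in place of $\alpha_{J_b}$. By Lemmas 8(a) and 10 and the triangle inequality, the bridging seam costs at most
$$(1+O(\eta))\operatorname{Area}(f|_{Q_{J_a}\setminus Q_{J_b}})+O(K^{-2}),$$
plus $O(\eta s_I^2)$ for each incident tile $I$. All seams at far forks are of this kind.

Second, every other seam between two tiles joins a near node $I$ to a near child $J$. Both tile arches approximate $\alpha_J$. By Lemmas 8(b) and 10(a), the seam costs $O(\eta(s_I^2+s_J^2))$.

Third, if a child $J$ of a kept unmarked node $I$ is not kept, then we cap the corresponding arch. This costs $O(\ell_J^2+\eta^2s_I^2)$. The nodes $J$ of this kind inside one $I^*$ partition $I^*$, and each is shorter than $|I^*|/K^5$. By Lemma 7(d), their squared sizes sum to $O(n^2K^{-5})$. Over all $I^*$, this gives $O(n^2K^{-3})$.

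The rectangles $W_I$ of kept nodes and the regions $Q_{J_a}\setminus Q_{J_b}$ have disjoint interiors. Each tile meets three seams. Hence, by (4), the total cost is at most
$$(1+O(\eta))A+O(\eta+nK^{-2}+n^2K^{-3})=A+O(\eta).\qquad∎$$

### 4.4 Algorithm

**Theorem 12 (Approximation Scheme).** *Given a closed polygon $P$ in $\mathbb R^d$ and $0<\varepsilon\le1/2$, one can compute a piecewise linear filling of $P$ with rational vertices, $(n/\varepsilon)^{O(1)}$ triangles, and area at most $(1+\varepsilon)\sigma(P)$. The algorithm is deterministic and takes $2^{O(d\log^3(1/\varepsilon))}(nB)^{O(1)}$ bit operations.*

*Proof.* While three consecutive vertices are collinear, cut off the degenerate triangle that they span. This does not change $\sigma$. If at most three vertices remain, their triangle is optimal. Otherwise, Lemmas 4 and 5 give a simple polygon of polynomial bit size, joined to $P$ by an annulus of area at most $\eta\,\sigma(P)$.

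Scaling this polygon by a suitable power of two puts its minimum area in $[1,4]$. By Lemma 5, there are polynomially many candidate scales. We try all of them and keep the smallest resulting filling of $P$.

For each scale, list the tiles. Their number is $2^{O(d\log^3M)}(nB)^{O(1)}$. Let $U(\alpha,m)$ be the least cost of completing an assembly below the arch $\alpha$ with at most $m$ tiles. It is the minimum of the cost of a cap, if one is allowed, and
$$\min\ \big\{\tau(\alpha,\beta)+\operatorname{Area}(\mathsf t)+U(\beta',m')+U(\beta'',m'')\big\}.$$
Here $m',m''\ge0$ satisfy $m'+m''=m-1$, and $\mathsf t$ ranges over the tiles whose outer arch $\beta$ has the labels of $\alpha$. Its other arches are $\beta'$ and $\beta''$.

We compute $U(p_0,K^8)$, with labels $(1,n)$, and an assembly attaining it. The time is polynomial in $K$ and the number of tiles. An assembly has $K^{O(1)}$ triangles, so it suffices to compute triangle areas to precision $K^{-O(1)}$. By Theorem 11, the best filling has area at most $(1+O(\eta))\sigma(P)$. We take $\eta$ to be a small constant times $\varepsilon$. ∎

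Applied to $\alpha\bar\beta$, the theorem also approximates the minimum homotopy area between two polygonal paths $\alpha,\beta$ in $\mathbb R^d$ with common endpoints.

## 5 Hardness in Three Dimensions

In this section, we construct polygons whose least area encodes a discrete energy minimization problem. We then encode satisfiability in that problem.

### 5.1 Selecting Boundary Profiles

A *profile* is a nonzero, compactly supported, continuous piecewise linear function $\phi:\mathbb R\to\mathbb R$. We count its sign changes among its breakpoints. Its harmonic extension $u_\phi$ to $\mathbb H$ and a harmonic conjugate $v_\phi$ are given by
$$(u_\phi+iv_\phi)(\zeta)=\frac1{\pi i}\int\frac{\phi(x)}{x-\zeta}\,dx.\tag{5}$$
The Dirichlet form $\mathcal E(\phi,\psi)=\int_{\mathbb H}\nabla u_\phi\cdot\nabla u_\psi$ has the classical expressions
$$\mathcal E(\phi,\psi)=\frac1{2\pi}\int|\xi|\,\hat\phi\,\overline{\hat\psi}\,d\xi=-\frac1\pi\iint\phi'(x)\psi'(y)\log|x-y|\,dx\,dy.\tag{6}$$
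We write $\mathcal E(\phi)=\mathcal E(\phi,\phi)$. For disjoint supports, integration by parts gives
$$\mathcal E(\phi,\psi)=-\frac1\pi\iint\frac{\phi(x)\psi(y)}{(x-y)^2}\,dx\,dy.\tag{7}$$

A *selection instance* consists of disjoint closed intervals $J_1,\dots,J_k$, each with a finite nonempty list of profiles supported in its interior. All supports are pairwise disjoint, and each profile has a *price* $c_\phi$. A *selection* picks one profile from each list. If $\Phi$ is the sum of the selected profiles, then the *value* of the selection is
$$\tfrac12\mathcal E(\Phi)+\sum_{\phi\text{ selected}}c_\phi.$$
Let $\mathrm{OPT}$ be the least value. The instance has *magnitude* $\Lambda$, an integer at least $2$, if all endpoints, breakpoints, values at breakpoints, and prices are rationals of absolute value at most $\Lambda$, with a common denominator at most $\Lambda$.

**Lemma 13 (Realizing a Selection Instance).** *From a selection instance of magnitude $\Lambda$, one can compute in polynomial time a closed polygon $P\subset\mathbb R^3$ and positive rationals $a_0\le\Lambda^{O(1)}$ and $t\ge\Lambda^{-O(1)}$ such that*
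$$|\sigma(P)-a_0-t^2\,\mathrm{OPT}|\le t^2/100.$$
*The coordinates of $P$ have numerators and a common denominator of size $\Lambda^{O(1)}$.*

*Proof.* Put $\mu=\Lambda^{-c}$ for a large integer constant $c$, and let $\kappa=\mu^4$ and $t=\mu^6$. We write $\Lambda^*$ for any bound $\Lambda^{O(1)}$ whose exponent does not depend on $c$. We use coordinates $(x,y,z)$, and write $|X|$ for the area of a plane region $X$.

*The polygon.* Let $\Omega=[-1/\mu,1/\mu]\times[0,1/\mu]$, in the plane $z=0$. For each profile $\phi$ on $J_g$, we attach two regions below $\Omega$.

- The *teeth* $T_\phi$ are the rectangles $[a-\kappa,b+\kappa]\times[-2\kappa,0]$, one for each component $[a,b]$ of the support of $\phi$.
- The *flag* $G_\phi$ is a triangle with apex at the right endpoint of $J_g$ and base on the line $y=-\mu/8$. Its area is given by
$$2|G_\phi|=2|T_\phi|+\kappa-t\|\phi\|_1-t^2c_\phi.\tag{8}$$

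The flag areas are positive, and all teeth and flags together have area at most $\Lambda^*\kappa$. We can therefore place the flags with disjoint interiors, each within distance $\mu$ of its apex.

Let $\iota$ traverse $J_g$ from left to right. Let $o_\phi$ follow $\iota$, but detour around each tooth of $T_\phi$. Let $\tilde o_\phi$ be the same path, lifted to height $t\phi(x)$ along the bottoms of the teeth. The vertical region between $o_\phi$ and $\tilde o_\phi$ has area $t\|\phi\|_1$. Let $b_\phi$ be the boundary loop of $G_\phi$, based at its apex.

Number the profiles on $J_g$ by $1,\dots,N_g$. We obtain $P$ from $\partial\Omega$ by replacing each $J_g$ with the path
$$(\tilde o_1b_1\bar o_1)\cdots(\tilde o_{N_g}b_{N_g}\bar o_{N_g})\ \iota\ \bar b_1\cdots\bar b_{N_g}.\tag{9}$$
Put $a_0=|\Omega|+\sum_\phi(2|G_\phi|+t\|\phi\|_1)-k\kappa$. By (8), every selection satisfies
$$|\Omega|+\sum_{\text{selected}}2|T_\phi|+\sum_{\text{unselected}}\big(2|G_\phi|+t\|\phi\|_1\big)=a_0+t^2\sum_{\text{selected}}c_\phi.\tag{10}$$

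*Upper bound.* Fix an optimal selection, and suppose that it picks profile $j$ in (9). For each $i\ne j$, flatten $\tilde o_i$ to $o_i$, contract $b_i$ and $\bar b_i$, and cancel $o_i\bar o_i$. This leaves $\tilde o_jb_j\bar o_j\iota\bar b_j$. Contract $\bar o_j\iota$ across the teeth, and cancel $b_j\bar b_j$. Only $\tilde o_j$ remains.

Once this is done on every interval, the curve bounds the graph of a function $tU$ over the union of $\Omega$ and the selected teeth. On the teeth, we take $U(x,y)=\Phi(x)$. On $\Omega$, we take $u_\Phi$ times a cutoff that falls from $1$ to $0$ between the radii $1/(2\mu)$ and $1/\mu$. Between these radii, (5) gives $|u_\Phi|\le\Lambda^*\mu$ and $|\nabla u_\Phi|\le\Lambda^*\mu^2$. Hence
$$\int|\nabla U|^2\le\mathcal E(\Phi)+\Lambda^*\mu.$$
By approximation in $W^{1,2}$ with fixed boundary values, we may take $U$ to be Lipschitz. Using $\sqrt{1+s}\le1+s/2$ and (10), we obtain
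$$\sigma(P)\le a_0+t^2(\mathrm{OPT}+\Lambda^*\mu).$$

*Every efficient filling makes a selection.* Let $F$ be any filling of $P$. Call $T_\phi$ or $G_\phi$ *covered* if the projection of $F$ to the $xy$-plane contains its whole interior. The projection of $P$ has winding number one in $\Omega$ and zero elsewhere. By Observation 1(d), almost every point of $\Omega$ is swept at least once, and almost every point of a covered region is swept at least twice.

Puncture the plane at interior points of two different flags of $J_g$. By (9), the projection of $P$ is then homotopic to a commutator of two loops. Each loop winds once around one puncture and not around the other. The fundamental group is free, and the two loops are independent in homology, so they do not commute. Thus the projection of $F$ contains one of the punctures. The same argument applies to one puncture in $T_\phi$ and one in $G_\phi$.

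Consequently, each interval has at most one uncovered flag, and if $G_\phi$ is uncovered, then $T_\phi$ is covered. If some interval has no uncovered flag, then (8) shows that the projected area alone is at least $a_0+\kappa-\Lambda^*t$. This exceeds $a_0+t^2\mathrm{OPT}$, since $|\mathrm{OPT}|\le\Lambda^*$. We may therefore assume that the uncovered flags define a selection, with sum $\Phi$.

*Lower bound near the unselected profiles.* For unselected $\phi$, let $Y_\phi=\operatorname{supp}\phi\times[-3\kappa,-\kappa]$. We claim that the part of $F$ above $Y_\phi$ has area at least $t\|\phi\|_1$. Put $w(y)=\max(0,\kappa-|y+2\kappa|)$, and apply the 1-Lipschitz map
$$(x,y,z)\longmapsto\big(x,\ \max(-w(y),\min(z,w(y)))\big).$$
All heights on $P$ are at most $\kappa$ in absolute value. So the image of $P$ winds once around each point strictly between the axis and the graph of $t\phi$. Every preimage of such a point lies above $Y_\phi$. The claim follows from Observation 1(d).

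*Lower bound on the remainder.* Let $X$ be the union of $\Omega$, the selected teeth, and all flags. Each $Y_\phi$ is at distance at least $\kappa$ from $X$. Choose a smooth cutoff $\chi$ that equals $1$ on $X$, is supported in the open $\kappa$-neighborhood of $X$, and has $|\nabla\chi|=O(1/\kappa)$. Define
$$V(x,y)=t\,\chi(x,y)\,v_\Phi(x,y+\mu).$$
The derivative of (5) is the same integral with $\phi'$ in place of $\phi$. Hence $v_\Phi$ and its gradient are at most $\Lambda^*/\mu$ at heights above $\mu/2$. It follows that $V$ is smooth, that $|\nabla V|\le\Lambda^*t/\mu$ on $X$, and that $|\nabla V|\le\Lambda^*t/(\kappa\mu)\le1$ everywhere.

Let $\mathbf n$ be the cross product of the two partial derivatives of $F$. The Cauchy–Schwarz inequality gives
$$|\mathbf n|\ge|\mathbf n_3|\sqrt{1-|\nabla V|^2}+|V_x\mathbf n_2-V_y\mathbf n_1|.\tag{11}$$
We integrate (11) over the part of the disk that lies above none of the sets $Y_\phi$.

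For the first term, use the multiplicities found above, the inequality $\sqrt{1-s}\ge1-s/2-s^2$, and $\int_\Omega|\nabla V|^2\le t^2\mathcal E(\Phi)$. Its integral is at least
$$|\Omega|+\sum_{\text{selected}}2|T_\phi|+\sum_{\text{unselected}}2|G_\phi|-\frac{t^2}2\mathcal E(\Phi)-\Lambda^*\Big(\frac{t^2\kappa}{\mu^2}+\frac{t^4}{\mu^6}\Big).$$

The second term is the absolute value of the pullback of $dz\wedge dV$, which vanishes above every $Y_\phi$. By Stokes' theorem, its integral is at least $\oint_Pz\,dV$. Only the selected profiles contribute to this boundary integral. With $h=\mu-2\kappa$, the Cauchy–Riemann equations and (6) give
$$\oint_Pz\,dV=t^2\int\Phi(x)\,\partial_xv_\Phi(x,h)\,dx=\frac{t^2}{2\pi}\int|\xi|e^{-h|\xi|}|\hat\Phi|^2d\xi\ge t^2\big(\mathcal E(\Phi)-h\|\Phi'\|_2^2\big).$$

Adding the three contributions and using (10), we obtain
$$\operatorname{Area}(F)\ge a_0+t^2(\mathrm{OPT}-\Lambda^*\mu).$$
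The lemma follows when $c$ is large enough. ∎

### 5.2 Prescribing Interactions

For rational weight functions $\lambda,\lambda'$ with disjoint finite supports in $\mathbb Z$, put
$$[\lambda,\lambda']=\sum_{a\ne b}\frac{\lambda(a)\lambda'(b)}{(a-b)^2}.$$
This is the discrete form of the integral in (7).

**Lemma 14 (Prescribed Interactions).** *For each $q\ge2$, there is an integer $H=2^{O(q^4\log q)}$ with the following property. Let $E_{rs}\in\{0,1\}$ for $1\le r<s\le q$, and let $1/\delta$ be a positive integer. In time polynomial in $q$ and $\log(1/\delta)$, one can compute nonzero weight functions $\lambda_1,\dots,\lambda_q$ such that:*

- *$\lambda_s$ is supported in $X_s=\{(s-1)q^2+1,\dots,sq^2\}$;*
- *its weights are multiples of $\delta/(qH)$, and $\|\lambda_s\|_1\le H$;*
- *$|[\lambda_r,\lambda_s]-E_{rs}|\le\delta$ for $r<s$.*

*Proof.* Let $\lambda_0$ be a unit weight at $0$, and put $E_{0s}=q$. We construct the functions in order. We maintain that, for $s\ge1$, the function $\lambda_s$ has at most $s$ nonzero weights, and that $|\lambda_s(a_s)|\ge1$ at some point $a_s$. Put $a_0=0$.

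At step $s$, the earlier supports contain at most $q^2$ points $a$. Choose equally many points $x\in X_s$. Borchardt's identity [5] states that
$$\det\Big(\frac1{(x-a)^2}\Big)=\det\Big(\frac1{x-a}\Big)\operatorname{per}\Big(\frac1{x-a}\Big).$$
The Cauchy determinant on the right is nonzero, and the permanent is positive. So the matrix on the left is invertible. Since $1\le x-a\le q^3$, clearing denominators and applying Cramer's rule bounds the entries of its inverse by $2^{O(q^4\log q)}$.

We can therefore find $\lambda$ on $X_s$ such that $\sum_x\lambda(x)/(x-a)^2$ equals $E_{rs}/\lambda_r(a_r)$ at each $a=a_r$, and vanishes at the other earlier support points. The prescribed values have absolute value at most $q$. Hence $\|\lambda\|_1\le H-1$ for a suitable $H$ depending only on $q$, and
$$[\lambda_r,\lambda]=E_{rs}\qquad(0\le r<s).$$

Now minimize $\|\lambda\|_1$ subject to these $s$ equations, by linear programming. A basic optimal solution has at most $s$ nonzero weights. The equation for $r=0$ forces $\|\lambda\|_1\ge q$, so some weight has absolute value at least $1$. Round the nonzero weights away from zero to multiples of $\delta/(qH)$, and call the result $\lambda_s$. Rounding changes $\lambda$ by at most $\delta/H$ in norm, and so it changes each interaction by at most $\delta$. ∎

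### 5.3 The Reduction

By the sparsification lemma [16], the Exponential Time Hypothesis implies that 3-SAT on $m$ clauses cannot be decided in time $2^{o(m)}$.

**Theorem 15 (Hardness of Plateau's Problem).** *Consider simple closed polygons $P$ in $\mathbb R^3$ with integer vertices.*

(a) *Given $P$ and a rational number $a$, it is NP-hard to decide whether $\sigma(P)\le a$.*

(b) *Under the Exponential Time Hypothesis, no algorithm approximates $\sigma(P)$ within a factor $1+\varepsilon$ in time $2^{o(\log^{10/9}(1/\varepsilon))}(nB)^{O(1)}$. In particular, there is no fully polynomial-time approximation scheme.*

*Proof.* Take a 3-SAT formula with $m\ge2$ clauses, and let $2\le k\le m$. Divide the clauses into $k$ groups of size at most $\lceil m/k\rceil$. A *state* of a group is an assignment to its variables that satisfies its clauses. Each group has at most $N=8^{\lceil m/k\rceil}$ states, which we number from $1$. If some group has none, the formula is unsatisfiable.

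For groups $g\ne h$ and a state $j$ of $g$, let $\theta_{gh}(j)\in\{1,\dots,N\}$ encode the values that $j$ gives to the variables shared by $g$ and $h$. We use the same encoding for $\theta_{hg}$. The formula is satisfiable exactly when some choice of states makes the nonnegative integer
$$D(j_1,\dots,j_k)=\sum_{g<h}\big(\theta_{gh}(j_g)-\theta_{hg}(j_h)\big)^2$$
equal to zero.

Apply Lemma 14 with $q=k(k-1)$, indexing the weight functions by the ordered pairs $(g,h)$ in lexicographic order. We prescribe interaction $1$ between $(g,h)$ and $(h,g)$, and interaction $0$ otherwise. Let $J_g$ be the interval spanned by the sets $X_{(g,h)}$, extended by $1/3$ at each end.

Let $\psi$ be the symmetric tent function with support $[-\delta,\delta]$ and integral $1$. For a state $j$ of group $g$, define
$$\phi_{g,j}(x)=\sum_{h\ne g}\theta_{gh}(j)\sum_a\lambda_{(g,h)}(a)\,\psi(x-a-3j\delta).$$
For $\delta<1/(12N)$, these profiles have disjoint supports in the interiors of their intervals. By (7), for $g\ne h$,
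$$\mathcal E(\phi_{g,j},\phi_{h,j'})=-\frac1\pi\theta_{gh}(j)\theta_{hg}(j')+O(k^2N^3H^2\delta).$$
As the price of $\phi_{g,j}$, take a multiple of $\delta$ within $\delta$ of
$$\frac1{2\pi}\sum_{h\ne g}\theta_{gh}(j)^2-\frac12\mathcal E(\phi_{g,j}).$$
The last integral in (6) has a closed form in logarithms, so the prices can be computed in polynomial time.

For a suitable $1/\delta=(kNH)^{O(1)}$, every selection has value within $1/100$ of $D/(2\pi)$. The instance has $Nk^{O(1)}$ breakpoints, and its magnitude satisfies
$$\log\Lambda=O(m/k+k^8\log k).$$

Apply Lemma 13. Using Lemma 4 on the polygon with denominators cleared, we make it simple while changing its least area, in the original units, by at most $t^2/100$. The resulting polygon satisfies
$$\sigma(P)\le a_0+0.03\,t^2\ \text{ if the formula is satisfiable},\qquad\sigma(P)\ge a_0+0.12\,t^2\ \text{ otherwise}.$$
After scaling to integer coordinates, we have $n=Nk^{O(1)}$ and $B=O(\log\Lambda)$. An approximation with $\varepsilon=\Lambda^{-O(1)}$ distinguishes the two cases.

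For $k=m$, the reduction takes polynomial time, which proves (a). For $k=\lceil m^{1/10}\rceil$, it takes time $2^{O(m^{9/10})}$, and $\log(1/\varepsilon)=O(m^{9/10})$. An algorithm as in (b) would then decide 3-SAT in time $2^{o(m)}$. ∎

## 6 Conclusions

The minimum homotopy area of a polygon admits an efficient polynomial-time approximation scheme in every fixed dimension, although computing it exactly is NP-hard already in $\mathbb R^3$. Under the Exponential Time Hypothesis, the optimal exponent $c$ in a running time of the form $2^{O(\log^c(1/\varepsilon))}(nB)^{O(1)}$ lies between $10/9$ and $3$. Determining it remains open. We have not tried to optimize the polynomial factors, and the algorithm as stated is not practical.

The NP-hardness proof uses exponentially large coordinates. It would be interesting to know whether the exact problem stays hard for polynomially bounded coordinates, or for fillings of lattice loops in $\mathbb Z^3$ by unit squares. Another question is whether the approximation scheme extends to annuli, which describe free homotopies between two closed curves, and to surfaces of any fixed genus.
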